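\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=25mm,top=20mm,bottom=25mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\cle}{\preccurlyeq}
\newcommand{\dle}{\trianglelefteq}

\begin{document}

\title{The $N$-BBM with genetic drift\\ and a stochastic free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract} In the $N$-BBM, $N$ Brownian particles on the line branch at rate one, and each birth is compensated by killing the leftmost particle. We add Moran resampling at rate $\gamma$ per pair, so that selection and genetic drift act on the same time scale. We prove that, as $N\to\infty$, the empirical measure converges to a Fleming--Viot process that loses mass at the left end of its support. This gives a diffusion limit for truncation selection. The limit is the unique solution of a stochastic free boundary problem. For every $\gamma>0$ it has a unique random traveling wave, which is reached at exponential rate at least $\gamma/2$, uniformly in $N$. As $\gamma\to0$ the speed is $\sqrt2-(1+o(1))\pi^2/(\sqrt2\log^2\gamma)$ and the shape converges to the minimal deterministic wave. As $\gamma\to\infty$ the speed is asymptotic to $\chi_\infty/\sqrt\gamma$, where $\chi_\infty$ is given in terms of Kingman's coalescent.

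\paragraph{Keywords} Truncation selection. Fleming--Viot process. Free boundary problems. Brunet--Derrida systems. Random traveling waves.

\section{Introduction}

Brunet and Derrida \cite{BD97} studied the effect of noise on Fisher--KPP fronts through populations of constant size in which only the rightmost individuals survive. Geneticists call this rule truncation selection \cite{CK79}. Its best known continuous version is the $N$-BBM of Maillard \cite{Mai16}. De Masi, Ferrari, Presutti and Soprano-Loto \cite{DFPS19} showed that the empirical measure of the $N$-BBM has a deterministic limit. This limit solves a free boundary problem, whose global well-posedness is due to Berestycki, Brunet and Penington \cite{BBP19}. Similar laws of large numbers hold for many other selection rules \cite{DR11,Ata20,GS21,AMW26,Mer26}. In all of them the randomness of reproduction is lost in the limit.

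The classical regime of population genetics is a different one. There selection is weak enough to compete with genetic drift, and the limit is a diffusion. This is well understood when selection acts through a bounded fitness function \cite{EK93} or through polynomial frequency dependence \cite{CHS22}. For truncation selection on a continuous trait, to our knowledge, no diffusion limit has been constructed. We construct it here and determine its long time behavior.

Fix $N\ge2$ and $\gamma\ge0$. The $N$ particles perform independent standard Brownian motions and jump in two ways.
\begin{itemize}
\item \emph{Selection.} For each particle, at rate $1$, the leftmost particle jumps onto it.
\item \emph{Resampling.} For each ordered pair of distinct particles, at rate $\gamma/2$, the second jumps onto the first.
\end{itemize}
Let $X^N_t$ be the empirical measure at time $t$. It belongs to $\cP$, the probability measures on $\R$ with the weak topology. The case $\gamma=0$ is the $N$-BBM.

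We also consider the \emph{Wright--Fisher model with truncation}. Fix an integer $k\ge1$ and put $\delta=k/N$. At each of the times $\delta,2\delta,\dots$, there are $N+k$ children, who choose their parents independently and uniformly. They receive independent centered Gaussian displacements of variance $\delta$, and the $N$ rightmost children form the next generation.

\begin{theorem}\label{t1}
Suppose that $X^N_0\to\mu$ in $\cP$ and that the resampling rates satisfy $\gamma_N\to\gamma\in[0,\infty)$. Then $X^N$ converges in law in $D([0,\infty),\cP)$ to a continuous Markov process $X$, whose law depends only on $\mu$ and $\gamma$. The Wright--Fisher model with truncation converges to the same process, with $\gamma=1/k$.
\end{theorem}

To describe the limit, write $\mu(f)=\int f\,d\mu$, $\Var_\mu(f)=\mu(f^2)-\mu(f)^2$ and $L(\mu)=\inf\operatorname{supp}\mu$.

\paragraph{Stochastic free boundary problem (SFBP).} Find a continuous adapted $\cP$-valued process $X$ with $X_0=\mu$ such that, with $L_t=L(X_t)$ and for every $f\in C_c^\infty(\R)$,
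\begin{align}
M_t(f)&=X_t(f)-X_0(f)-\int_0^t\big[X_s(\tfrac12f''+f)-f(L_s)\big]ds\label{mp}
\end{align}
is a martingale with $\langle M(f)\rangle_t=\gamma\int_0^t\Var_{X_s}(f)\,ds$. Here $f(-\infty)=0$.

For $\gamma=0$ this is a weak form of $u_t=\frac12u_{xx}+u$ on $(L_t,\infty)$, with $u(L_t,t)=0$ and $\int u=1$. For $\gamma>0$ we pass to the tail $U_t(x)=X_t((x,\infty))$. Put
\[
\beta(u)=u\one\{u<1\},\qquad \sigma(a,u)=\one\{a<u\}-u ,
\]
let $W$ be a white noise on $[0,\infty)\times(0,1)$, and consider
\begin{equation}\label{spde}
dU_t=\big[\tfrac12\partial_x^2U_t+\beta(U_t)\big]dt+\sqrt\gamma\int_0^1\sigma(a,U_t)\,W(dt,da).
\end{equation}
A solution of \eqref{spde} is the tail of a continuous adapted $\cP$-valued process that satisfies the equation when tested against $C_c^\infty(\R)$.

\begin{theorem}\label{t2}
For every $\mu\in\cP$ and $\gamma\ge0$ the SFBP has a solution, which is unique in law and is the process of Theorem \ref{t1}. Almost surely $L_t>-\infty$ for almost every $t$. The tail of $X$ has the law of the pathwise unique strong solution of \eqref{spde}.
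\end{theorem}

From now on the value $N=\infty$ refers to the solution of the SFBP. Let $\cP_1$ be the set of $\mu\in\cP$ with a finite first moment, with the Wasserstein distance $d$, which is the $L^1$ distance between tails. Let $\mathbf d$ be the Wasserstein distance between laws on $(\cP_1,d)$. Denote by $\bar\mu$ the mean of $\mu$ and by $\hat\mu$ its centered translate, and put $\Gamma(\mu)=\frac12\iint|x-y|\,\mu(dx)\mu(dy)$.

\begin{theorem}\label{t3}
Let $\gamma>0$ and $2\le N\le\infty$. The centered process $\hat X$ has a unique stationary law $\nu_{N,\gamma}$ on $\cP_1$. There are a number $v(N,\gamma)$ and a constant $C_\gamma$, the latter independent of $N$, such that for every initial state $\mu\in\cP_1$ and every $t\ge0$,
\begin{align*}
\mathbf d\big(\Law(\hat X_t),\nu_{N,\gamma}\big)&\le C_\gamma(1+\Gamma(\mu))\,e^{-\gamma t/2},\\
\big|E\bar X_t-\bar\mu-v(N,\gamma)\,t\big|&\le C_\gamma(1+\Gamma(\mu)).
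\end{align*}
The speed $v(N,\gamma)$ is the stationary expectation of $\bar X-L(X)$. As $N\to\infty$, $\nu_{N,\gamma}\to\nu_{\infty,\gamma}$ and $v(N,\gamma)\to v(\infty,\gamma)$.
\end{theorem}

Two quantities govern the speed. The first is the effective population size
\[
m=\frac{N(1+\alpha)}{N+\alpha},\qquad\text{where }\alpha=\frac2\gamma,
\]
with $m=1+\alpha$ when $N=\infty$. For the second, take Kingman's coalescent tree with $n$ leaves and pair rate one. Run a Brownian motion along its branches, starting from $0$ at the root, and let $\chi_n$ be the expected position of the rightmost leaf. We shall see that $\chi_\infty=\sup_n\chi_n$ is finite.

\begin{theorem}\label{t4}
(a) There are constants $C,m_0$ such that, for all $2\le N\le\infty$ and $\gamma>0$ with $m\ge m_0$,
\[
\Big|v(N,\gamma)-\sqrt2+\frac{\pi^2}{\sqrt2\,\log^2m}\Big|\le C\,\frac{\log\log m}{\log^3m}.
\]
(b) For every $2\le N\le\infty$, $\ \sqrt\gamma\,v(N,\gamma)\to\chi_N$ as $\gamma\to\infty$.
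\end{theorem}

Without resampling, the $\log^{-2}$ correction was predicted in \cite{BD97} and first proved, for branching random walks, by B\'erard and Gou\'er\'e \cite{BG10}. The Fisher--KPP equation with space-time white noise has a theory parallel to the one above. Mueller and Tribe \cite{MT95} derived it from particle systems, and Mueller and Sowers \cite{MS95} found its random wave. Its speed for weak and for strong noise was obtained in \cite{MMQ11} and \cite{MMR21}. These results do not apply to \eqref{spde}, where the noise is white in the rank variable and the reaction term is discontinuous.

The removal term $-\delta_{L_t}$ is neither a continuous function of $X_t$ nor of the form $X_t(dx)$ times a bounded function. So the usual routes to uniqueness, Girsanov's theorem and moment duality, are not available, and we rely on monotonicity. Cutting mass from the left preserves the stochastic order and contracts $L^1$ distances. These two facts are used in \cite{DFPS19} to trap the $N$-BBM between auxiliary processes; their counterparts here are Proposition \ref{dom}(a) and inequality \eqref{oneside}. The form of the noise in \eqref{spde} and the Yamada--Watanabe argument for it come from Dawson and Li \cite{DL12} and Xiong \cite{Xio13}, who treated the neutral case. The test function in Section \ref{s7} is the standard one of \cite{BD97,BBS13}. The main new ingredient is a pair of barriers for the position of the population whose distance is bounded uniformly in $t$ and $N$.

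Section \ref{s2} states the comparison results, which are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} proves Theorems \ref{t1} and \ref{t2}. Sections \ref{s6} and \ref{s7} prove Theorems \ref{t3} and \ref{t4}. In Section \ref{s8} we show that weak noise selects the minimal deterministic wave. The letter $C$ denotes universal constants.

\section{Domination and barriers}\label{s2}

\paragraph{The particle system as a semimartingale.} Let $N<\infty$ and $f\in C_b^2$. The process $M(f)$ defined by \eqref{mp} is a martingale with jumps at most $2\|f\|_\infty/N$ and predictable bracket
\begin{equation}\label{qv}
\langle M(f)\rangle_t=\int_0^t\Big[\gamma\Var_{X_s}(f)+\frac1NX_s\big(f'^2+(f-f(L_s))^2\big)\Big]ds .
\end{equation}
Let $G_t$ be the heat semigroup. Using the test function $e^{-s}G_{t-s}f$ and dropping the removal term, we get
\begin{equation}\label{mto}
EX_t(f)\le e^tX_0(G_tf),\qquad f\ge0 .
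\end{equation}

\paragraph{Contraction.} The function $\beta$ is discontinuous, but it jumps downwards. For $0\le u'<u\le1$,
\begin{equation}\label{oneside}
\beta(u)-\beta(u')\le u-u',\qquad \int_0^1\big(\sigma(a,u)-\sigma(a,u')\big)^2da\le u-u'.
\end{equation}

\begin{proposition}\label{contr}
If $U$ and $U'$ solve \eqref{spde} with the same noise, then
\[
E\int(U_t-U'_t)^+dx\le e^t\,E\int(U_0-U'_0)^+dx .
\]
\end{proposition}

\paragraph{Ranked process.} For $N<\infty$ order the particles as $x_1\ge\dots\ge x_N$, and let $g_k=x_k-x_{k+1}$ be the gaps. For $i\ne j$, the \emph{move} $(i,j)$ deletes $x_j$ and repeats $x_i$. It occurs at rate $\gamma/2+\one\{j=N\}$. Between moves, as for any ranked system of independent Brownian motions \cite{Sar19},
\begin{equation}\label{ranked}
dx_k=dB_k+d\Lambda_k-d\Lambda_{k-1}.
\end{equation}
Here the $B_k$ are independent Brownian motions, $\Lambda_0=\Lambda_N=0$, and $\Lambda_k$ is continuous, nondecreasing and grows only when $g_k=0$.

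\paragraph{Partial orders.} Let $q_\mu:(0,1)\to\R$ be the left-continuous quantile function of $\mu$. Write
\[
\mu\cle\mu'\ \text{ if }\ q_\mu\le q_{\mu'},\qquad\quad \mu\dle\mu'\ \text{ if }\ q_{\mu'}-q_\mu\ \text{ is nondecreasing}.
\]
For $N$ particles these relations mean $x_k\le x'_k$ for all $k$, and $g_k\le g'_k$ for all $k$, respectively. We denote by $X^\circ$ the process started from $\delta_0$. Note that $\delta_0\dle\mu$ for every $\mu$.

\begin{proposition}\label{dom}
Let $N<\infty$ and $\gamma\ge0$.

(a) Let $Y$ be a system of $N$ particles in $[-\infty,\infty)$ with $Y_0\cle X_0$. Suppose that $Y$ follows the rules of $X$, except that it may omit the selection jumps and may send particles to $-\infty$ at stopping times. Then there is a coupling with $Y_t\cle X_t$ for all $t$.

(b) Let $X_0\dle X'_0$, and drive $X$ and $X'$ by the same moves and the same $B_k$. Then $X_t\dle X'_t$ for all $t$, and each $\Lambda_k-\Lambda'_k$ is nondecreasing.
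\end{proposition}

\paragraph{Barriers.} Let $N<\infty$ and $\gamma>0$. The moves change the number of particles to the right of a fixed point as a birth and death chain. This chain is absorbed at $0$ and $N$, and its generator is
\[
Q\phi(k)=\frac\gamma2k(N-k)\big[\phi(k+1)-2\phi(k)+\phi(k-1)\big]+k\big[\phi(k+1)-\phi(k)\big],\quad 0<k<N .
\]
The probability of absorption at $N$ is
\begin{equation}\label{h}
h(k)=1-\prod_{i=0}^{k-1}\frac{N-1-i}{N+\alpha-i}.
\end{equation}
Put $p_k=h(k)-h(k-1)$ and $w(k)=h(k)-k/N$, and define
\[
H(X)=\sum_{k=1}^Np_kx_k,\qquad S(X)=H(X)-\bar X=\sum_{k=1}^{N-1}w(k)g_k .
\]
Thus $H$ is the expected position of the particle that would take over the population if the Brownian motions were frozen. The upper and lower barriers are
\[
a_t=EH(X^\circ_t),\qquad b_t=E\bar X^\circ_t .
\]

\begin{proposition}\label{bar}
Let $K_\gamma=C(\gamma^{-2}+\gamma^{-3/2})$, with $C$ large enough.

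(a) Under the coupling of Proposition \ref{dom}(b),
\[
E\,d(\hat X_t,\hat X'_t)\le(2+\gamma)\,e^{-\gamma t/2}\big(S(X'_0)-S(X_0)\big).
\]

(b) The limit $v=\lim_tb_t/t$ exists, and for all $t$,
\[
0\le b_t\le vt\le a_t\le b_t+K_\gamma,\qquad E\big[\bar X^\circ_t-L(X_t^\circ)\big]\le v .
\]

(c) For every initial state $\mu$, we have $S(\mu)\le(1+\alpha)\Gamma(\mu)$ and
\[
-K_\gamma\le E\bar X_t-\bar\mu-vt\le K_\gamma+S(\mu).
\]
\end{proposition}

\paragraph{Sketch of the proofs of the theorems.} Any limit point of $X^N$ removes mass at a location that is neither to the right of $L_t$ nor outside the support. So it solves the SFBP, and Proposition \ref{contr} shows that there is only one such process. The constants in Proposition \ref{bar} do not depend on $N$, and Theorem \ref{t3} follows by letting $N\to\infty$. Finally, the inequalities $b_T/T\le v\le a_T/T$ reduce Theorem \ref{t4} to estimates at a single time $T$.

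\section{Domination. Proof of Propositions \ref{dom} and \ref{bar}}\label{s3}

\paragraph{Proof of Proposition \ref{dom}.} A move replaces $(x_k)$ by $(x_{r(k)})$, where the nondecreasing map $r$ depends only on $(i,j)$. Hence it preserves $\cle$. Each new gap is a sum, possibly empty, of old gaps, so it also preserves $\dle$.

(a) Use the same moves in both systems. After each move, pair the particles of equal rank and give paired particles the same Brownian increments until the next move. Each $Y$-particle stays to the left of its partner, and sending it to $-\infty$ does not change this. A selection move performed by $X$ alone can only increase its ranked vector.

(b) We use the comparison theorem for the Skorokhod problem in the orthant \cite{KW96,Sar19}. Let $P$ be a nonnegative matrix with zero diagonal and spectral radius less than one. Consider the solutions $Z=z+\xi+(I-P)\Lambda$ and $Z'=z'+\xi+(I-P)\Lambda'$ with the same continuous input $\xi$. The theorem says that if $z\le z'$, then $Z\le Z'$ and $\Lambda-\Lambda'$ is nondecreasing. By \eqref{ranked},
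\[
dg_k=dB_k-dB_{k+1}+2\,d\Lambda_k-d\Lambda_{k-1}-d\Lambda_{k+1}.
\]
This has the required form, with regulator $2\Lambda$ and with $P$ equal to half the adjacency matrix of a path. Apply the theorem between consecutive moves. \qed

\begin{lemma}\label{hl}
The function $h$ is increasing and concave, with $h(0)=0$, $h(1)=m/N$, $h(N)=1$ and $Qh=0$. For $0<k<N$ and $u=k/N$,
\begin{equation}\label{wb}
\frac{\alpha}{1+\alpha}\,u(1-u)\le w(k)\le\min\big\{\alpha u,\ \alpha\sqrt{1-u},\ (1+\alpha)u(1-u)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{h}, $p_1=(1+\alpha)/(N+\alpha)$ and $p_{k+1}/p_k=(N-k)/(N-k+\alpha)$. This gives the first assertions. Also
\[
w(k)=(1-u)\Big[1-\prod_{i=0}^{k-1}\Big(1+\frac\alpha{N-i}\Big)^{-1}\Big].
\]
The bracket is at least $1-(1+\alpha/N)^{-k}$. By concavity in $k$, this is at least $u[1-(1+\alpha/N)^{-N}]\ge u\alpha/(1+\alpha)$. The bracket is at most $\sum_{i<k}\alpha/(N-i)\le\alpha\log\frac1{1-u}$, which gives the first two upper bounds. The third is a convex combination of $w\le\alpha u$ and $w\le1-u$.
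\end{proof}

\paragraph{Proof of Proposition \ref{bar}.} If $\phi(0)=0$, then
\begin{equation}\label{ibp}
\sum_k\big(\phi(k)-\phi(k-1)\big)x_k=\int\big[\phi(NU(x))-\phi(N)\one\{x<0\}\big]dx .
\end{equation}
So the moves give this functional the drift $\sum_kQ\phi(k)\,g_k$. Take $\phi(k)=k/N$ and $\phi=h$, and use \eqref{ranked}. Since $\sum_k\frac kNg_k=\bar X-L$, we find that
\begin{equation}\label{two}
\bar X_t-\int_0^t\sum_k\frac kN\,g_k(s)\,ds\qquad\text{and}\qquad H(X_t)-\sum_k(p_k-p_{k+1})\Lambda_k(t)
\end{equation}
are martingales. The coefficients $p_k-p_{k+1}$ are positive.

(a) Put $\Delta_k=g'_k-g_k\ge0$ and $\Delta S=S(X')-S(X)=\sum_kw(k)\Delta_k$. By \eqref{two} and Proposition \ref{dom}(b), the process $\Delta S_t+\int_0^t\sum_k\frac kN\Delta_k\,ds$ is a supermartingale. By \eqref{wb}, $k/N\ge\gamma w(k)/2$. Therefore
\begin{equation}\label{decay}
E\,\Delta S_t\le e^{-\gamma t/2}\,\Delta S_0 .
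\end{equation}
Increasing the $k$-th gap by $\Delta_k$ changes the centered quantile function by $2u(1-u)\Delta_k$ in $L^1$, where $u=k/N$. The lower bound in \eqref{wb} then gives $d(\hat X_t,\hat X'_t)\le(2+\gamma)\Delta S_t$.

(b) Couple $X^\circ$ with the process started from an arbitrary $\mu$. By \eqref{two} and Proposition \ref{dom}(b),
\begin{equation}\label{incr}
E\bar X_t-\bar\mu\ge b_t\ge0,\qquad EH(X_t)-H(\mu)\le a_t .
\end{equation}
Take $\mu=X^\circ_s$. It follows that $b$ is superadditive and $a$ is subadditive. It also follows that $b'_t=E[\bar X^\circ_t-L(X^\circ_t)]$ is nondecreasing. From \eqref{decay}, the difference $\varsigma_t=a_t-b_t=ES(X^\circ_t)$ satisfies
\[
\varsigma_{s+t}\le\varsigma_t+e^{-\gamma t/2}\varsigma_s .
\]
Next, $S=\int w(NU(x))\,dx$, so \eqref{wb}, Jensen's inequality and \eqref{mto} give
\[
\varsigma_t\le\alpha\int_0^\infty EU^\circ_t(x)\,dx+\alpha\int_{-\infty}^0\big(1-EU^\circ_t(x)\big)^{1/2}dx\le C\alpha e^t\sqrt t .
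\]
Iterating the previous inequality with step $t_0=\min(1,1/\gamma)$, we obtain
\[
\sup_t\varsigma_t\le\frac{C\alpha\sqrt{t_0}}{1-e^{-\gamma t_0/2}}\le K_\gamma .
\]
By Fekete's lemma, $\sup_tb_t/t=\lim_tb_t/t=\lim_ta_t/t=\inf_ta_t/t$. This common value is $v$, and $b'_t\uparrow v$.

(c) The bound on $S(\mu)$ follows from \eqref{wb}, because $\Gamma(\mu)=\int U(1-U)\,dx$. The rest follows from \eqref{incr}, part (b) and $\bar X\le H(X)$. \qed

\section{Uniqueness. Proof of Proposition \ref{contr}}\label{s4}

Let $\psi_n\in C^2(\R)$ be the Yamada--Watanabe functions. They are convex, vanish on $(-\infty,0]$ and increase to $z^+$. They satisfy $0\le\psi_n'\le1$ and $z\psi_n''(z)\le2/n$, and $\psi_n''$ is bounded. Let $\rho_\eta$ be a smooth compactly supported mollifier, and put $D=U-U'$ and $D^\eta=\rho_\eta*D$.

For fixed $x$, the process $D^\eta_t(x)$ is a real semimartingale. By Jensen's inequality and \eqref{oneside}, its bracket grows at rate at most $\gamma\,\rho_\eta*|D_t|(x)$. Convexity gives $\psi_n'(D^\eta)\,\partial_x^2D^\eta\le\partial_x^2\psi_n(D^\eta)$. Let $\varrho(x)=1/\cosh(\varepsilon x)$, so that $\varrho''\le\varepsilon^2\varrho$. We apply It\^o's formula, integrate against $\varrho$ and integrate by parts:
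\begin{multline*}
E\int\psi_n(D^\eta_t)\varrho\,dx\le E\int\psi_n(D^\eta_0)\varrho\,dx+E\int_0^t\!\!\int\Big[\frac{\varepsilon^2}2\psi_n(D^\eta_s)\\
+\psi_n'(D^\eta_s)\,\rho_\eta*\big(\beta(U_s)-\beta(U'_s)\big)+\frac\gamma2\psi_n''(D^\eta_s)\,\rho_\eta*|D_s|\Big]\varrho\,dx\,ds .
\end{multline*}
For fixed $n$ the expression in brackets is bounded, and it converges for almost every $x$ as $\eta\to0$. Since $\psi_n'(D)=0$ where $D\le0$, \eqref{oneside} bounds the limit by $(1+\varepsilon^2/2)D_s^++\gamma/n$. Letting $n\to\infty$ and using Gronwall's lemma, we get
\[
E\int D_t^+\varrho\,dx\le e^{(1+\varepsilon^2/2)t}\,E\int D_0^+\varrho\,dx .
\]
Now let $\varepsilon\downarrow0$. \qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s5}

\paragraph{A common form for the two models.} In the continuous time model put $R^N(ds,dx)=ds\,\delta_{L(X^N_s)}(dx)$. In the Wright--Fisher model let $R^N$ give mass $1/N$ to the time and position of each discarded child. In both cases the time marginal of $R^N$ converges to Lebesgue measure, and
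\begin{equation}\label{compl}
x\le L(X^N_s)\qquad\text{for $R^N$-almost every }(s,x).
\end{equation}
Moreover, for $f\in C^\infty_b$ and uniformly on bounded time intervals,
\begin{gather}
X^N_t(f)=X^N_0(f)+\int_0^tX^N_s(\tfrac12f''+f)\,ds-\int_{[0,t]\times\R}f\,dR^N+M^N_t(f)+o(1),\label{pre}\\
\langle M^N(f)\rangle_t=\gamma\int_0^t\Var_{X^N_s}(f)\,ds+o(1).\notag
\end{gather}
Here $M^N(f)$ is a martingale whose largest jump tends to zero in probability.

In the first model this is \eqref{qv}. In the second, the increment of $M^N(f)$ in one generation is $N^{-1}\sum_{i\le N+k}[f(\xi_i)-X^N(G_\delta f)]$, where the $\xi_i$ are the positions of the children. They are conditionally i.i.d. So the increment has conditional variance $\delta[k^{-1}\Var_{X^N}(f)+O(1/N)]$ and fourth moment $O(N^{-2})$. The drift is as stated because $(1+\delta)G_\delta f=f+\delta(\frac12f''+f)+O(\delta^2)$.

\paragraph{Tightness.} Take $f_r:\R\to[0,1]$ smooth, equal to $0$ on $[-r,r]$ and to $1$ outside $[-2r,2r]$, with $|f_r''|\le C/r^2$. In both models $e^{-t}X^N_t(f_r)-Ct/r^2$ is a supermartingale, along the generation times in the second model. Hence
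\[
P\Big(\sup_{t\le T}X^N_t(f_r)>\varepsilon\Big)\le\varepsilon^{-1}e^T\big(X^N_0(f_r)+CT/r^2\big),
\]
which gives compact containment. By \eqref{pre} and the Aldous--Rebolledo criterion, each $X^N(f)$ is tight with continuous limits. Thus $X^N$ is tight with continuous limits. The $R^N$ are tight as measures on $[0,\infty)\times[-\infty,\infty]$.

Let $(X,R)$ be a limit point, with its natural filtration. Then $R(ds,dx)=ds\,\kappa_s(dx)$, where $\kappa$ is a progressive family of probability measures on $[-\infty,\infty]$. All terms in \eqref{pre} are bounded on bounded time intervals, so the martingale properties pass to the limit. Thus $X$ satisfies the SFBP with $\kappa_s(f)$ in place of $f(L_s)$.

\paragraph{The location of the removal.} We show in three steps that, almost surely, $L_s$ is finite and $\kappa_s=\delta_{L_s}$ for almost every $s$.

First take the test functions $1-f_r$ and let $r\to\infty$. The martingales tend to zero, and we get $\int_0^t\kappa_s(\R)\,ds=t$. So $\kappa_s(\R)=1$ for almost every $s$.

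Second, fix a rational $r$. Choose nonnegative continuous functions $\phi_+,\phi_-$ on $[-\infty,\infty]$ that are positive exactly to the right and to the left of $r$, respectively. By \eqref{compl}, the integral of $\phi_+(x)X^N_s(\phi_-)$ against $R^N$ vanishes. In the limit, $\kappa_s(\phi_+)X_s(\phi_-)=0$ for almost every $s$. Hence $\kappa_s((L_s,\infty))=0$.

Third, let $J$ be a bounded open interval with rational endpoints. Choose $f\in C_c^\infty$ nonnegative and positive exactly on $J$. The process $Z=X(f)$ is a nonnegative continuous semimartingale. By Tanaka's formula, $\int_0^t\one\{Z_s=0\}\,dZ_s$ is half its local time at $0$, and so it is nonnegative. When $Z_s=0$ we have $X_s(J)=0$, so $X_s(f'')=\Var_{X_s}(f)=0$. The same integral therefore equals $-\int_0^t\one\{Z_s=0\}\kappa_s(f)\,ds$. It follows that, for almost every $s$, $X_s(J)=0$ implies $\kappa_s(J)=0$. So $\kappa_s$ is carried by the support of $X_s$.

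The three steps prove the claim, and $X$ solves the SFBP.

\paragraph{Uniqueness.} Let $X$ be any solution of the SFBP. The first step above shows that $L_s>-\infty$ for almost every $s$. Multiplying by $1-f_r$ and letting $r\to\infty$, we extend \eqref{mp} to $f\in C_b^\infty$. Let $\phi\in C_c^\infty$ and $f(x)=\int_{-\infty}^x\phi$. Then
\begin{gather*}
X_s(f)=\int\phi\,U_s,\qquad X_s(f'')=\int\phi''U_s,\qquad X_s(f)-f(L_s)=\int\phi\,\beta(U_s),\\
\Var_{X_s}(f)=\int_0^1\Big(\int\phi(x)\,\sigma(a,U_s(x))\,dx\Big)^2da .
\end{gather*}
The last identity holds because $\int\phi(x)\one\{a<U_s(x)\}dx=f(q_{X_s}(1-a))$ for almost every $a$.

We now use the martingale representation theorem \cite[Theorem 8.2]{DZ92}. It says that a continuous square integrable martingale in a Hilbert space, with covariation $\int\Phi_s\Phi_s^*ds$, can be written as $\int\Phi\,dW$ on an extension of the probability space. Apply it to the martingales of a countable dense set of functions $\phi$, scaled so as to take values in $\ell^2$. We obtain a white noise for which $U$ solves \eqref{spde}, as in the neutral case \cite{Xio13}. Conversely, the identities above show that every solution of \eqref{spde} gives a solution of the SFBP.

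So \eqref{spde} has weak solutions, and Proposition \ref{contr} gives pathwise uniqueness. By the Yamada--Watanabe theorem in the general form of \cite{Kur07}, these two properties imply strong existence and uniqueness in law. Thus all limit points of $X^N$ have the same law. The Markov property follows from uniqueness in law. \qed

\section{Proof of Theorem \ref{t3}}\label{s6}

Let first $N<\infty$. Apply Proposition \ref{bar}(a) to the initial pairs $(\delta_0,X^\circ_s)$ and $(\delta_0,\mu)$. With $X$ started from $\mu$, we get
\begin{align}
\mathbf d\big(\Law(\hat X^\circ_t),\Law(\hat X^\circ_{t+s})\big)&\le(2+\gamma)K_\gamma\,e^{-\gamma t/2},\label{cauchy}\\
\mathbf d\big(\Law(\hat X^\circ_t),\Law(\hat X_t)\big)&\le(2+\gamma)(1+\alpha)\Gamma(\mu)\,e^{-\gamma t/2}.\label{forget}
\end{align}

Given $\mu\in\cP_1$, choose empirical measures $X^N_0$ with $d(X^N_0,\mu)\to0$. By \eqref{mto}, the function $|x|$ is uniformly integrable under the measures $EX^N_t$. Together with Theorem \ref{t1}, this shows that $\Law(X^N_t)\to\Law(X^\infty_t)$ for the distance $\mathbf d$. Therefore \eqref{cauchy} and \eqref{forget} also hold for $N=\infty$. For each $t$ the lower barrier $b_t$ converges as $N\to\infty$, and $|v-b_t/t|\le K_\gamma/t$. So $v(N,\gamma)$ has a limit $v(\infty,\gamma)$, and Proposition \ref{bar}(c) passes to the limit. This proves the second inequality of the theorem.

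The distance $\mathbf d$ is complete. By \eqref{cauchy}, $\Law(\hat X^\circ_t)$ has a limit $\nu_{N,\gamma}$, and \eqref{forget} gives the first inequality. The transition semigroup of $\hat X$ is $\mathbf d$-Lipschitz. For $N=\infty$ this follows from Proposition \ref{contr}. For $N<\infty$ it follows from Proposition \ref{bar}(a), by comparing two configurations with the one whose gaps are $\max(g_k,g'_k)$. Hence $\nu_{N,\gamma}$ is stationary. It is the only stationary law because it attracts every initial state. Since \eqref{cauchy} is uniform in $N$, we also have $\nu_{N,\gamma}\to\nu_{\infty,\gamma}$.

It remains to identify the speed. Whenever $EX_0(|x|)<\infty$,
\begin{equation}\label{mean}
E\bar X_t-E\bar X_0=\int_0^tE[\bar X_s-L_s]\,ds .
\end{equation}
For $N<\infty$ this is \eqref{two}. For $N=\infty$, use $f(x)=n\theta(x/n)$ in \eqref{mp}, where $\theta\in C_b^\infty$ is odd, concave on $[0,\infty)$ and equal to $x$ near $0$. Then let $n\to\infty$, using $L_s^+\le X_s(|x|)$ and monotone convergence for $L_s^-$. Starting from $\nu_{N,\gamma}$, the right side of \eqref{mean} is linear in $t$ and the left side is $v(N,\gamma)t+O(1)$. So the slope is $v(N,\gamma)$. \qed

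\section{Proof of Theorem \ref{t4}}\label{s7}

All bounds below are proved for $N<\infty$ with constants independent of $N$. They extend to $N=\infty$ by Theorem \ref{t3}.

For part (a) assume that $m$ is large. Then $1/N\le1/m$ and $\gamma\le3/m$. Given a length $\ell$, put
\[
T=\ell^4,\qquad c=\sqrt{2-\pi^2/\ell^2},\qquad f(y)=e^{cy}\sin(\pi y/\ell),\qquad \mathcal A\phi=\tfrac12\phi''-c\phi'+\phi .
\]
Then $\mathcal Af=0$. We use two values of $\ell$, both of the form $(\log m+O(\log\log m))/\sqrt2$. For such $\ell$,
\[
c=\sqrt2-\frac{\pi^2}{\sqrt2\log^2m}+O\Big(\frac{\log\log m}{\log^3m}\Big).
\]
So it is enough to prove $v\le c+C\ell^{-3}$ for one value and $v\ge c-C\ell^{-3}$ for the other.

\paragraph{Weak noise: upper bound.} Define $\ell$ by $e^{\sqrt2\ell}=m\log^8m$, and use the coordinate $y=x-ct$. All particles of $X^\circ$ are initially white. A particle becomes red when it reaches $y=\ell-1$, and a jumping particle takes the color of its target. Let $NJ_t$ be the number of times a white particle has reached this level up to time $t$.

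Let $F$ be the product of $f$ with a fixed nonnegative smooth function that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. On $(-\infty,\ell-1]$ we have $F\ge0$ and $\mathcal AF\le C$. The process
\[
\frac1N\sum_{\text{white}}F(y_i)+F(\ell-1)\,J_t
\]
starts from $0$ and has drift at most $C$. Indeed, resampling contributes no drift, removals can only decrease it, and the total mass is one. Since $F(\ell-1)\ge e^{\sqrt2\ell}/(C\ell)$, we get
\[
m\,EJ_T\le CmT\ell e^{-\sqrt2\ell}\le C\ell^{-3}.
\]

Let $\mathcal R_t$ be the number of red particles. Resampling changes it at the rates appearing in $Q$, and selection increases it at rate at most $\mathcal R_t$. So the jumps give $h(\mathcal R_t)$ a drift at most $Qh=0$. By concavity, each arrival at the level $\ell-1$ adds at most $h(1)=m/N$. Hence
\[
Eh(\mathcal R_T)\le m\,EJ_T\le C\ell^{-3}.
\]
Only red particles lie to the right of $cT+\ell$ at time $T$. Using \eqref{ibp} and $h(k)\le mk/N$,
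\[
H(X^\circ_T)\le cT+\ell+2T\,h(\mathcal R_T)+m\int_{2T}^\infty U^\circ_T(x)\,dx .
\]
By \eqref{mto}, the last term has expectation at most $me^{-T}\le1$. Therefore $v\le a_T/T\le c+C\ell^{-3}$.

\paragraph{Weak noise: lower bound.} Define $\ell$ by $e^{\sqrt2\ell}=m/\log^{20}m$. Put $\varepsilon=\ell^{-8}$ and use the coordinate $y=x-ct+\ell/2$. Let $Y$ start with $\lceil N\varepsilon e^{-c\ell/2}\rceil$ particles at $x=0$ and the others at $-\infty$. It follows the rules of $X$, except that up to time $T$ a particle is sent to $-\infty$ when $y$ hits $0$ or $\ell$. By Proposition \ref{dom}(a) we may assume $Y_t\cle X^\circ_t$. Test functions are set to zero at $-\infty$. Let $A_t$ be the fraction of finite particles, and let $\tau$ be the first time that $A_t=1$. Before $\tau$, selection removes no finite particle.

We first control the mass up to time $T$. Let $\eta=1/\ell$ and
\[
\phi(y)=e^{cy}\sin\frac{\pi(y+\eta)}{\ell+2\eta}.
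\]
Then $\mathcal A\phi=\lambda\phi$ with $0\le\lambda\le C/T$, and $\phi\ge\ell^{-2}e^{cy}$ on $[0,\ell]$. The process $e^{-\lambda t}Y_t(\phi)$ is a nonnegative supermartingale on $[0,T]$. Its initial value is at most $2\varepsilon$, because $N\varepsilon e^{-c\ell/2}\ge1$. Since $A_t\le Y_t(e^{cy})$, we obtain
\[
EY_t(e^{cy})\le C\ell^2\varepsilon\quad(t\le T),\qquad P(\tau\le T)\le C\ell^2\varepsilon=C\ell^{-6}.
\]

The process $Z_t=Y_t(f)$ is a martingale up to time $T\wedge\tau$, with $Z_0\ge\varepsilon$. By \eqref{qv}, its bracket grows at rate at most $(C/m)e^{c\ell}Y_t(e^{cy})$. Chebyshev's inequality gives
\[
P\big(Z_{T\wedge\tau}<\varepsilon/2\big)\le\frac{CT\ell^2e^{c\ell}}{m\varepsilon}\le C\ell^{-6}.
\]
Thus, with probability at least $1-C\ell^{-6}$, we have $\tau>T$ and $A_T\ge\varepsilon e^{-c\ell}/2\ge\ell^{12}/(Cm)$.

Condition on such an outcome, and put $T'=T+\log m$. From time $T$ until $\tau$, the process $e^{-(t-T)}A_t$ is a martingale. Its bracket grows at rate at most $(C/m)e^{-2(t-T)}A_t$, so its variance is at most $CA_T/m$. If $\tau>T'$, its value at $T'$ is less than $1/m\le A_T/2$. This has conditional probability at most $C/(mA_T)\le C\ell^{-12}$. After time $T$ the state $A=1$ is absorbing. Hence the event $\mathcal G=\{A_{T'}=1\}$ satisfies $P(\mathcal G^c)\le C\ell^{-6}$.

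At time $T$ all finite particles are to the right of $z=cT-\ell/2$. By \eqref{mto}, the expected fraction of finite particles to the left of $z-r$ at time $T'$ is at most $\min\{1,me^{-r^2/(2\log m)}\}$. Integrating over $r>0$, we get
\[
E\big[\bar X^\circ_{T'};\,\mathcal G\big]\ge zP(\mathcal G)-C\log m .
\]
In the same way \eqref{mto} gives $E(\bar X^\circ_{T'})^2\le CT^2$. By the Cauchy--Schwarz inequality, the contribution of $\mathcal G^c$ is at least $-CT\ell^{-3}$. So $b_{T'}\ge cT-C\ell$, and $v\ge b_{T'}/T'\ge c-C\ell^{-3}$. This proves (a).

\paragraph{Strong noise.} Let $\chi_n(s)$ be defined as $\chi_n$, but with the tree cut at depth $s$ and all lineages started from $0$ at that depth. By the Sudakov--Fernique inequality, applied conditionally on the tree, $\chi_n(s)\uparrow\chi_n$ as $s\to\infty$.

The time during which the tree has between $2^j+1$ and $2^{j+1}$ lineages has mean at most $2^{1-j}$. Over that period there are at most $2^{j+1}$ distinct Gaussian increments. Bounding their maximum in the usual way gives
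\[
\chi_\infty\le C\sum_{j\ge0}\sqrt{(j+1)2^{-j}}<\infty .
\]

Let $Y$ be the system without selection, started from $\delta_0$ and coupled so that $Y_t\cle X^\circ_t$. Then $E\bar Y_t=0$. A uniform sample of $n$ distinct particles of $Y_t$ has a Kingman genealogy with pair rate $\gamma$. By scaling and symmetry, its minimum has expectation $-\gamma^{-1/2}\chi_n(\gamma t)$. Therefore
\[
b'_t=b_t-EL(X^\circ_t)\le b_t+\gamma^{-1/2}\chi_N,\qquad\text{so that}\qquad b_t\le\gamma^{-1/2}\chi_N(e^t-1).
\]

Take $\gamma\ge1$ and $t=\gamma^{-1/2}$, so that $b_t\le C/\gamma$. By Proposition \ref{bar}(b),
\[
v\le\frac{b_t+K_\gamma}t\le\gamma^{-1/2}\chi_N+\frac C\gamma .
\]
For the lower bound, choose a uniform set $I$ of $n\le N$ ranks. The minimum of $X^\circ_t$ over $I$ exceeds that of $Y_t$ by at most the sum over $I$ of the differences of the ranked positions. This sum has expectation $nb_t$. Hence
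\[
v\ge b'_t\ge-EL(X^\circ_t)\ge\gamma^{-1/2}\chi_n(\sqrt\gamma)-\frac{Cn}\gamma .
\]
Multiply by $\sqrt\gamma$ and let $\gamma\to\infty$. Then take $n=N$, or let $n\to\infty$ if $N=\infty$. This proves (b). \qed

\section{Traveling waves}\label{s8}

For $\gamma=0$ the SFBP has a traveling wave for every speed at least $\sqrt2$. The slowest one has density
\[
\omega(x)=2xe^{-\sqrt2x}\,\one\{x>0\},
\]
whose mean is $\sqrt2$. By Theorem \ref{t3}, any positive amount of noise leaves a single wave in $\cP_1$. We now show that this wave approaches $\omega$. For the $N$-BBM without resampling, the corresponding selection principle is due to Berestycki and Tough \cite{BT24}. They also combine an ordering of profiles with the value of the speed.

\begin{theorem}\label{t5}
Let $\Pi_\gamma$ have law $\nu_{\infty,\gamma}$, and translate it so that its support begins at $0$. Then $E\,d(\Pi_\gamma,\omega)\to0$ as $\gamma\to0$.
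\end{theorem}

\begin{proof}
Let $r^\gamma$ be the quantile function of the translated $\Pi_\gamma$. By Theorems \ref{t3} and \ref{t4}, $E\int r^\gamma\to\sqrt2=\int q_\omega$. The order $\dle$ is closed under weak convergence. So Proposition \ref{dom}(b) and Theorem \ref{t1} give a coupling with $X^\circ_t\dle X_t$ also when $N=\infty$, for any initial law and any $\gamma\ge0$.

Let $\mu_t$ be the deterministic solution with $\gamma=0$ and $\mu_0=\delta_0$, and put $r_t=q_{\mu_t}-L(\mu_t)$. Comparison with the wave $\omega$ gives $r_t\le q_\omega$. We claim that $\sup_t\int r_t=\sqrt2$.

Suppose instead that $\int r_t\le c$ for all $t$, with $0<c<\sqrt2$. By \eqref{mean}, $L(\mu_t)\le\bar\mu_t\le ct$. Choose $\ell$ with $\lambda=1-c^2/2-\pi^2/(2\ell^2)>0$. Let $F$ be a mollification of $e^{cy}\sin(\pi y/\ell)\one_{[0,\ell]}(y)$, translated so that its support lies in $(0,\infty)$. Then $\frac12F''-cF'+F\ge\lambda F$, and $F$ vanishes at $L(\mu_t)-ct$. So the bounded function $Z_t=\mu_t(F(\cdot-ct))$ satisfies $Z'\ge\lambda Z$, and must be zero. As the translation is arbitrary, the support of $\mu_t$ is bounded above. But $\beta\ge0$ implies $U_t\ge G_tU_0>0$ for $t>0$. This contradiction proves the claim.

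Fix $t$. By Theorem \ref{t1} and a diagonal argument, $X^\circ_t\to\mu_t$ in probability as $\gamma\to0$. Comparing $X^\circ$ with the stationary process, we may assume that
\[
r^\gamma(a)\ge q_{X^\circ_t}(a)-q_{X^\circ_t}(a'),\qquad 0<a'<a<1 .
\]
Let $\gamma\to0$ and then $a'\to0$. By dominated convergence, $E\int(r_t-r^\gamma)^+\to0$. Therefore
\[
\limsup_{\gamma\to0}E\int|r^\gamma-q_\omega|=\limsup_{\gamma\to0}2E\int(q_\omega-r^\gamma)^+\le2\Big(\sqrt2-\int r_t\Big).
\]
By the claim, the right side can be made arbitrarily small.
\end{proof}

We leave two questions open. For $\gamma$ large the genealogy of the wave should be close to Kingman's coalescent. For $\gamma$ small, the predictions of \cite{BDMM07} suggest the Bolthausen--Sznitman coalescent on the time scale $\log^3(1/\gamma)$. The first question is to describe the genealogies in between. The second is to prove Theorem \ref{t1} for particles in $\R^d$ ranked by a general fitness function, where there is no closed equation for the tail.

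\end{document}
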